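# Relative hyperbolicity of mapping tori of hyperbolic groups: torsion and endomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the minimal relatively hyperbolic structure on the mapping torus of any injective endomorphism of any hyperbolic group. This removes both hypotheses, torsion-freeness and surjectivity, from a theorem of Dahmani and Krishna. In particular, such a mapping torus is hyperbolic if and only if it contains no Baumslag–Solitar group $BS(1,d)$. We also treat automorphisms of relatively hyperbolic groups with arbitrary peripheral subgroups. The main tool is a relative hyperbolicity criterion for groups of similarities of real trees.

## 1. Introduction

Let $\phi$ be an injective endomorphism of a finitely generated group $G$. Its *mapping torus* is
$$\Gamma=\langle G,t\mid t^{-1}gt=\phi(g),\ g\in G\rangle .$$

### Previous results

*Automorphisms.* Thurston [Th] and Brinkmann [Br] determined when $\Gamma$ is hyperbolic for surface groups and free groups. Relative hyperbolicity for free groups is due to Gautero–Lustig [GaL], Ghosh [Gh] and Dahmani–Li [DL]; the last paper also treats free products. Dahmani and Krishna [DK] proved that if $G$ is torsion-free hyperbolic, then $\Gamma$ is hyperbolic relative to the suspensions of the maximal polynomially growing subgroups. Their growth dichotomy extends to toral relatively hyperbolic groups, for which Coulon–Hilion–Horbez–Levitt [CHHL] found the exact growth types.

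*Torsion.* Dahmani–Krishna–Mutanguha [DKM] treated automorphisms of hyperbolic groups with torsion when $\Gamma$ contains no $\mathbb Z^2$, by showing that $G$ is then virtually torsion-free. This reduction is not available in general. By [KW], the non-residually finite hyperbolic group announced in [OA] gives hyperbolic groups that are not virtually torsion-free.

*Endomorphisms.* For free $G$, Mutanguha [Mu] proved that $\Gamma$ is hyperbolic if and only if it contains no $BS(1,d)$, and proposed extending this to torsion-free hyperbolic groups. Swathi Krishna [Kr] obtained relatively hyperbolic structures for endomorphisms preserving a free factor system. Linton [Lt] treated finitely generated mapping tori of free groups of infinite rank, relative to those of finite rank.

### New results

Define the *height* $\chi:\Gamma\to\mathbb Z$ by $\chi(G)=0$ and $\chi(t)=1$. Its kernel $K$ is the increasing union of the groups $G_n=t^nGt^{-n}$. Call $s\in\Gamma$ *positive* if $\chi(s)>0$. We work in either of two settings, both allowing torsion.

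**(A)** $G$ is hyperbolic and $\phi$ is any injective endomorphism. Put $\mathcal P=\emptyset$. Let $\mathcal C$ be the family of infinite cyclic subgroups $\langle c\rangle\le K$ such that $c$ is conjugate in $\Gamma$ to $c^d$ for some $d\ge2$.

**(B)** $G$ is hyperbolic relative to a conjugation-invariant family $\mathcal P$, and $\phi$ is an automorphism permuting $\mathcal P$. We assume that no member of $\mathcal P$ is virtually cyclic, since such members can be discarded. Put $\mathcal C=\mathcal P$.

An *alphabet* $F$ is the union of a finite subset of $K$ and finitely many members of $\mathcal C$. Write $|\cdot|_F$ for word length in $F$. A sequence $(k_n)$ in $K$ is *polynomial* if $|k_n|_F$ is bounded by a polynomial in $n$ for some alphabet $F$. For positive $s$, put
$$\operatorname{Pol}(s)=\{k\in K:\ (s^{-n}ks^n)_{n\ge0}\text{ is polynomial}\}.$$
For $g\in G$, let $\|g\|_F$ be the least $F$-length of a $G$-conjugate of $g$.

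If $\mathcal C=\emptyset$, as for automorphisms of hyperbolic groups, this is ordinary polynomial growth. The family $\mathcal C$ is needed in (A). Under $a\mapsto a^2$, $b\mapsto b^2$, every nontrivial conjugacy class of $F_2$ grows exponentially, yet $\Gamma=BS(1,2)*_{\langle t\rangle}BS(1,2)$ is not hyperbolic relative to proper subgroups.

**Main Theorem.** *Assume (A) or (B). Let $\mathcal Q$ be the family of normalizers in $\Gamma$ of the infinite groups $\operatorname{Pol}(s)$.*

1. *The family $\mathcal Q$ consists of finitely many conjugacy classes, and $\Gamma$ is hyperbolic relative to $\mathcal Q$. The normalizer of an infinite $\operatorname{Pol}(s)$ has the form $\operatorname{Pol}(s)\rtimes\mathbb Z$.*
2. *The members of $\mathcal Q$ are parabolic in every relatively hyperbolic structure on $\Gamma$ in which the members of $\mathcal P$ are parabolic. In (A), no member of $\mathcal Q$ is hyperbolic relative to proper subgroups.*
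3. *Let $g\in G$ have infinite order. If $g$ lies in a member of $\mathcal Q$, then $\|\phi^n(g)\|_F$ grows at most polynomially for some alphabet $F\subset G$. Otherwise it grows at least exponentially for every alphabet.*

**Corollary 1.** *Let $\phi$ be an automorphism of any hyperbolic group $G$. The maximal infinite subgroups of $G$ all of whose elements have polynomially growing conjugacy classes are quasiconvex. They form an almost malnormal family with finitely many conjugacy classes, and $G\rtimes_\phi\mathbb Z$ is hyperbolic relative to their suspensions. Every conjugacy class grows at most polynomially or at least exponentially.*

**Corollary 2.** *For an injective endomorphism $\phi$ of any hyperbolic group $G$, the following are equivalent.*

1. *$\Gamma$ is hyperbolic.*
2. *$\Gamma$ contains no $BS(1,d)$ with $d\ge1$.*
3. *There are no $n,d\ge1$ and $g\in G$ of infinite order such that $\phi^n(g)$ is conjugate in $G$ to $g^d$.*

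**Corollary 3.** *The mapping torus of every injective endomorphism of a hyperbolic group satisfies the Farrell–Jones conjecture in $K$- and $L$-theory.*

Corollary 1 is the theorem of [DK] with torsion allowed. Corollary 2 settles the ascending case of the extension proposed in [Mu], and to my knowledge is new even for torsion-free groups. For automorphisms, Corollary 3 was known for virtually torsion-free $G$ [BFW] and for one-ended $G$ [AGH]; the general case is left open in [AGH].

The central new step is Theorem 3.1, which replaces the usual flaring arguments. We apply it to the limit tree of a train track map (§§4–5) to reduce the problem to one-ended groups. We construct the peripheral structure in §6 and identify it in §7.

## 2. Background

A group $L$ is *hyperbolic relative to* $\mathcal Q$ if it acts cocompactly, with finite edge stabilizers, on a connected fine hyperbolic graph whose infinite vertex stabilizers are the members of $\mathcal Q$. *Fine* means that each edge lies in finitely many circuits of each length. We allow $\mathcal Q=\emptyset$ and $\mathcal Q=\{L\}$. Elements and subgroups of members of $\mathcal Q$ are *parabolic*. The other elements of infinite order are *loxodromic*.

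For finitely generated $L$ we use the following standard facts [Bo1, Hr, O1].

**(R1)** Members of $\mathcal Q$ are finitely generated and self-normalizing. Distinct members have finite intersection. An infinite subgroup without loxodromic elements is parabolic.

**(R2)** If $g$ is loxodromic, the commensurator $E(g)$ of $\langle g\rangle$ is two-ended, and its conjugates may be added to $\mathcal Q$ [O2]. So virtually $\mathbb Z^2$ subgroups are parabolic, as is any element $c$ of infinite order conjugate to $c^d$ with $d\ge2$.

**(R3)** If members of $\mathcal Q$ are themselves relatively hyperbolic, they may be replaced, equivariantly, by their peripheral subgroups [DS, Cor. 1.14].

Fix a finite generating set $S$, with word metric $d_S$, and conjugacy representatives $Q_i$ of $\mathcal Q$. A *relative geodesic* is a geodesic in the Cayley graph for $S\sqcup\bigsqcup Q_i$. There is a constant $\Delta$ with the following two properties.

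**(R4)** Each vertex on a side of a relative geodesic triangle is within $d_S$-distance $\Delta$ of a vertex on another side [O1, Thm. 3.26].

**(R5)** If $a,b\in Q_i$ are joined by a concatenation of three relative geodesics having no edge with both ends in $Q_i$, then $d_S(a,b)\le\Delta$ [O3, Prop. 3.2].

If a finitely generated group acts on a simplicial tree with finitely generated edge stabilizers, then the vertex stabilizers are finitely generated. We subdivide trees when needed to avoid inversions.

Let $H\le K$ be finitely generated, and let $s$ be positive with $s^{-1}Hs\le H$. We call $\langle H,s\rangle$ a *sub-torus with base $H$*. Its elements have the form $s^ihs^{-j}$ with $i,j\ge0$. So it is the mapping torus of $h\mapsto s^{-1}hs$, and it meets $K$ in $\bigcup_j s^jHs^{-j}$.

## 3. Groups of similarities of real trees

In this section $\Gamma$ is any group with an epimorphism $\chi:\Gamma\to\mathbb Z$. It acts on an $\mathbb R$-tree $R$ so that $\gamma$ multiplies distances by $\lambda^{-\chi(\gamma)}$, where $\lambda>1$.

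Arcs are compact and nondegenerate, and $|A|$ denotes length. Arcs $A,B$ are *$\varepsilon$-close* if
$$|A\cap B|\ge\varepsilon\max(|A|,|B|).$$
Fix finitely many arcs $e_i$ with $0<\kappa\le|e_i|\le1$. An *$n$-tile* is an arc $\gamma e_i$ with $\chi(\gamma)=n$. Its length lies in $[\kappa\lambda^{-n},\lambda^{-n}]$.

**Theorem 3.1.** *Assume the following.*

- **(T1)** *The tiles cover $R$, and the abstract graph whose edges are the tiles and whose vertices are their endpoints is connected.*
- **(T2)** *Each $n$-tile can be subdivided into $(n+1)$-tiles.*
- **(T3)** *For all arcs $A,B$ and all $\varepsilon>0$, only finitely many $\gamma\in\Gamma$ make $\gamma A$ and $B$ $\varepsilon$-close.*

*Then there is an invariant set $V\subset R$, containing all branch points, such that $\Gamma$ is hyperbolic relative to the infinite stabilizers of points of $V$.*

Call an arc *flat* if it lies in a tile. By (T1), every arc is a finite concatenation of flat arcs. By (T3), arcs have finite stabilizers, and for each $\varepsilon$ there are finitely many orbits of $\varepsilon$-close pairs of tiles.

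### The graph

**Lemma 3.2.** *There is $\delta\in(0,1)$ with the following property. Let $I,J$ be tiles whose intersection is an arc $[z,w]$, and fix successive subdivisions of both. Suppose $3\lambda^{-n}\le d(z,w)$. For $m\ge n$, let $I_m$ and $J_m$ be the $m$-tiles of these subdivisions that contain an initial segment of $[z,w]$. Then there is $m\ge n$ such that $I_m$ and $J_m$ are $\delta$-close, and either $I_m$ shares an endpoint with $I_n$ or $J_m$ shares one with $J_n$.*

*Proof.* Let $a_m$ and $b_m$ be the endpoints of $I_m$ and $J_m$ in $(z,w]$. Put $\alpha_m=\lambda^md(z,a_m)$ and $\beta_m=\lambda^md(z,b_m)$. Then $I_m$ and $J_m$ are $\min(\alpha_m,\beta_m)$-close.

The $m$-tiles following $I_m$ and $J_m$ towards $w$ lie in $[z,w]$. If $\alpha_m,\beta_m<\kappa/2$, these two tiles are $\kappa/2$-close. By (T3), $|\alpha_m-\beta_m|$ then belongs to a fixed finite set. So there is $\theta\in(0,\kappa/(2\lambda))$, independent of all choices, such that
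$$\alpha_m,\beta_m<\theta\ \Longrightarrow\ \alpha_m=\beta_m .$$
Moreover, if $\alpha_m<\theta$, then $d(z,a_m)$ is less than the length of any $(m+1)$-tile. In that case $a_{m+1}=a_m$ and $\alpha_{m+1}=\lambda\alpha_m$.

Put $\delta=\theta/\lambda$. If $\alpha_n,\beta_n\ge\delta$, take $m=n$. Otherwise, say $\alpha_n<\delta$, and take the first $m>n$ with $\alpha_m\ge\delta$. Then $a_m=a_n$ and $\alpha_m<\theta$. Either $\beta_m\ge\theta$ or $\beta_m=\alpha_m$, so $\beta_m\ge\delta$. ∎

Let $V$ be the set of endpoints of arcs of the form $I\cap J$, where $I,J$ are tiles, possibly equal. Define a graph $Y$ with vertex set $V$. Its edges are the arcs $[z,a]$, where $z$ is an endpoint of $I\cap J$ for some $\delta$-close tiles $I,J$, and $a\ne z$ is an endpoint of $I$.

Every tile is an edge, and every edge is flat. In Lemma 3.2, $z$ is an endpoint of $I_m\cap J_m$. So every vertex is adjacent to an endpoint of a tile, and $Y$ is connected. The action on $Y$ has finitely many orbits of edges and finite edge stabilizers.

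**Lemma 3.3.** *$Y$ is fine.*

*Proof.* It suffices to show that there are finitely many orbits of circuits of each length $n$. Suppose not. After translating, there are infinitely many circuits of length $n$ sharing an edge $E$ that is a longest edge of each, measured in $R$. Choose a set $\mathcal E\ni E$ of edges that is maximal subject to lying in infinitely many of these circuits. Discard the other circuits.

The set $\mathcal E$ is a proper subset of a circuit, so some point $z$ is an endpoint of exactly one member of $\mathcal E$. A member containing $z$ in its interior uses two directions at $z$. Hence some direction at $z$ is used by an odd number of members. So there is an arc $W$ whose interior points each lie in an odd number of members of $\mathcal E$.

A closed path in a tree, made of finitely many arcs, passes through all but finitely many points an even number of times. Each remaining circuit therefore has an edge outside $\mathcal E$ that overlaps $W$ in length at least $|W|/n$. This edge has length at most $|E|$, so by (T3) there are finitely many possibilities for it. This contradicts the maximality of $\mathcal E$. ∎

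### Positions of flat arcs

Let $A$ be flat, and let $n$ be the least integer with $3\lambda^{-n}\le|A|$. Choose a tile containing $A$ and subdivide it into $n$-tiles. Those that overlap $A$ in an arc form a *chain for $A$*. A chain is a path in $Y$ with at most $N=3\lambda/\kappa+2$ edges. Let $\pi(A)\in V$ be a vertex of a chain for $A$.

If $A$ and $B$ are $\varepsilon$-close flat arcs, then any chains for them contain a pair of $\varepsilon/N^2$-close tiles. Hence
$$d_Y(\pi(A),\pi(B))\le C(\varepsilon),\tag{1}$$
whatever choices are made. In particular, $\pi$ is well defined and equivariant up to a bounded error. We write $u\sim v$ when $d_Y(u,v)$ is bounded by a constant depending only on the action and the tiles.

**Lemma 3.4.** *If $I,J$ are tiles, $I\cap J=[z,w]$ and $w'\in(z,w]$, then $\pi[z,w']\sim z$.*

*Proof.* Apply Lemma 3.2 with the integer $n$ that defines $\pi[z,w']$. Each of $I_n,J_n$ belongs to a chain for $[z,w']$. One of them has an endpoint that is also an endpoint of $I_m$ or $J_m$, and this endpoint is equal or adjacent to $z$. ∎

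**Lemma 3.5.** *A point outside $V$ has valence two and is interior to a tile. If $z\in V$ and $w\ne z$, then $\pi[z,w']\sim z$ for all $w'\in(z,w]$ sufficiently near $z$.*

*Proof.* Call a direction at $z$ *terminal* if it is represented by an arc $[z,w]=I\cap J$. Thus $z\in V$ exactly when $z$ has a terminal direction. Let $\eta$ be a nonterminal direction at $z$. A tile $I$ using $\eta$ contains $z$ in its interior, so it uses a second direction $\eta'$.

Suppose $\eta'$ is also nonterminal. Then any tile through $z$ that uses one of $\eta,\eta'$ uses both. Let $U$ be the union of the two corresponding components of $R\setminus\{z\}$. A tile with one endpoint in $U$ has both endpoints in $U$. By (T1), $R=U\cup\{z\}$. So $z$ has valence two and $z\notin V$. This proves the first assertion.

Now let $z\in V$. For a terminal direction, use Lemma 3.4. For a nonterminal direction $\eta$, we have just shown that $\eta'$ is terminal. Two short arcs of equal length from $z$, in directions $\eta$ and $\eta'$, have flat union. Each is $1/2$-close to that union, so (1) and Lemma 3.4 apply. ∎

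### Hyperbolicity

We use Bowditch's criterion [Bo2, Prop. 3.1]. A connected graph is hyperbolic if one can assign to each pair of vertices $x,y$ a connected subgraph $\mathcal L(x,y)$ containing them so that, for some constant $h$:

- $\mathcal L(x,y)$ has diameter at most $h$ when $d(x,y)\le1$;
- $\mathcal L(x,y)$ lies in the $h$-neighbourhood of $\mathcal L(x,z)\cup\mathcal L(z,y)$ for all $x,y,z$.

Let $x\ne y$ be in $V$ and let $p\in[x,y]$. Let $\rho_{xy}(p)$ be the supremum of the radii of flat subarcs of $[x,y]$ centred at $p$, or $0$ if there are none. The function $\rho_{xy}$ is $1$-Lipschitz. It has finitely many zeros, and they lie in $V$ by Lemma 3.5.

When $\rho_{xy}(p)>0$, let $A_{xy}(p)$ be the subarc of $[x,y]$ centred at $p$ of *length* $\rho_{xy}(p)$. It is flat. Put
$$\Lambda(x,y)=\{\pi(A_{xy}(p)):\rho_{xy}(p)>0\},\qquad\Lambda(x,x)=\{x\}.$$
We check that the neighbourhoods of these sets, of a fixed large radius, satisfy the criterion.

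*Connectedness.* On an interval where $\rho_{xy}>0$, nearby points give $1/2$-close arcs. Near a zero $z$ we have $\rho_{xy}(p)=d(z,p)$, so $A_{xy}(p)$ is $1/2$-close to $[z,p]$. Hence $\pi(A_{xy}(p))\sim z$ by Lemma 3.5. So $\Lambda(x,y)\cup\{x,y\}$ is coarsely connected, with a uniform constant.

*Adjacent vertices.* If $[x,y]$ is an edge, it is flat, and $\rho_{xy}(p)=d(p,\{x,y\})$. Points $p$ near $x$ or $y$ contribute a bounded set, as just shown. For the other $p$, the arcs $A_{xy}(p)$ are $\varepsilon$-close to $[x,y]$ for a single $\varepsilon>0$. So $\Lambda(x,y)$ is bounded. The bound is uniform because there are finitely many orbits of edges.

*Triangles.* We may assume that $x,y,z\in V$ are distinct. Let $m$ be their median in $R$. Consider $A=A_{xy}(p)$ and put $r=\rho_{xy}(p)>0$. By symmetry, assume $p\in[x,m]$.

If $d(p,m)>r$, then $\rho_{xz}(p)=r$ and $A=A_{xz}(p)$. So assume $d(p,m)\le r$. Let $p'\in[x,p]$ be at distance $r/2$ from $p$.

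Suppose first that $\rho_{xz}(m)\le2r$. Then $r/2\le\rho_{xz}(p')\le4r$, and $A_{xz}(p')$ overlaps $A$ in length at least $r/4$. So $\pi(A)\sim\pi(A_{xz}(p'))$.

Suppose now that $\rho_{xz}(m)>2r$. The subarc $B\subset[x,z]$ of radius $2r$ about $m$ is flat and contains $[p',p]$. So $\pi(A)\sim\pi(B)$. There are two cases.

- *$\rho_{yz}(m)\le2r$.* Let $q\in[m,z]$ be at distance $r$ from $m$. Then $r\le\rho_{yz}(q)\le3r$, and $A_{yz}(q)$ overlaps $B$ in length at least $r$. So $\pi(B)\sim\pi(A_{yz}(q))$.

- *$\rho_{yz}(m)>2r$.* Put $r'=\min(\rho_{xz}(m),\rho_{yz}(m))$. Choose tiles $I\supset A_{xz}(m)$ and $J\supset A_{yz}(m)$. Then $I\cap J$ has $m$ as an endpoint. It contains the initial segments $W$ and $W'$ of $[m,z]$ of lengths $r$ and $r'/2$. By (1) and Lemma 3.4,
$$\pi(B)\sim\pi(W)\sim m\sim\pi(W').$$
Finally, $W'$ is $1/2$-close to the shorter of $A_{xz}(m)$ and $A_{yz}(m)$.

In every case $\pi(A)$ is uniformly near $\Lambda(x,z)\cup\Lambda(z,y)$. So $Y$ is hyperbolic, and Theorem 3.1 is proved. ∎

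## 4. Train tracks

Fix an integer $M$. For a finitely generated group $G$, let $\mathcal T(G)$ be the class of minimal metric simplicial $G$-trees, other than points and lines, whose edge stabilizers have order at most $M$.

The *natural vertices* of such a tree are its branch points and the points of valence two whose stabilizer swaps the two directions. They cut the tree into *natural edges*. Let $\nu(G)$ be the supremum of the number of orbits of natural edges over $\mathcal T(G)$, or $0$ if this class is empty.

**Lemma 4.1.** *The number $\nu(G)$ is finite. If $v$ is a vertex of $T\in\mathcal T(G)$, then $\nu(G_v)<\nu(G)$.*

*Proof.* Put $\beta(T)=\sum_e1/|G_e|-\sum_v1/|G_v|$. The sums run over orbits, stabilizers are setwise, and $1/\infty=0$. This number is unchanged by subdivision, including subdivision of inverted edges. It is also unchanged by collapsing a non-loop edge of the quotient whose group equals an incident vertex group. When no such collapse is possible, Linnell's theorem [Li] bounds the number of edges of the quotient in terms of $G$ and $M$. So $\beta$ is bounded above on $\mathcal T(G)$.

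Now take only the branch points as vertices, allowing inversions. The number of orbits of edges equals the number of orbits of natural edges. All valences are at least three, so $\sum_v1/|G_v|\le\frac23\sum_e1/|G_e|$. Since $|G_e|\le2M$, there are at most $6M\beta(T)$ orbits of edges.

For the second assertion, we may assume that $\nu(G_v)>0$ is realized by a tree $\Sigma$. Blow up the orbit of $v$ into copies of $\Sigma$, attaching each old edge at a vertex fixed by its finite stabilizer. The result lies in $\mathcal T(G)$, and natural vertices of $\Sigma$ remain natural. The copies of $\Sigma$ contribute at least $\nu(G_v)$ orbits of natural edges, and the old edges contribute at least one more. ∎

In the rest of this section and in §5 we assume:

**(∗)** *$G$ is finitely generated and acts on a simplicial tree $T_0$ with edge stabilizers of order at most $M$. The injective endomorphism $\phi$ sends elliptic subgroups to elliptic subgroups.*

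Let $\mathcal T_0\subset\mathcal T(G)$ consist of the trees in which all vertex stabilizers of $T_0$ are elliptic. A *representative* is a Lipschitz map $f:T\to T$, with $T\in\mathcal T_0$, such that $f(gx)=\phi(g)f(x)$.

A representative is *straight* if it sends vertices to vertices and each edge linearly onto a geodesic or a point. For edge orbit representatives $e_i$, its *transition matrix* has as $(i,j)$ entry the number of translates of $e_j$ in $f(e_i)$.

The next proposition is a version of the Bestvina–Handel theorem [BH]; see [Bes] for the Lipschitz viewpoint and [Ly] for graphs of groups. We give a proof because we need torsion and non-surjectivity together.

**Proposition 4.2.** *Suppose $G$ is neither virtually cyclic nor elliptic in $T_0$. Then there is a straight representative $f:T\to T$ satisfying one of the following.*

- **(a)** *Some $\phi^k(G)$ fixes a point of $T$.*
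- **(b)** *The transition matrix is irreducible, and there is $\lambda\ge1$ such that every $f^n$ embeds every edge, stretching it uniformly by $\lambda^n$.*

*Proof.* Representatives exist on the minimal subtree of $T_0$. Assume that (a) never holds.

*Step 1: rounding.* Let $f$ be a representative with Lipschitz constant less than $\mu$. We find a straight representative, with at most $\nu(G)$ orbits of edges, whose matrix has spectral radius at most $\mu$.

Let $e_i$ represent the orbits of natural edges, with lengths $l_i$. Let $\sigma_i$ be the geodesic between the images of the endpoints of $e_i$. For $p$ interior to $e_j$, put $a_{ij}(p)=\#(Gp\cap\sigma_i)$. Let $\bar A_{ij}$ be the mean of $a_{ij}$ over $e_j$. Then
$$\sum_j\bar A_{ij}l_j=|\sigma_i|<\mu l_i,$$
so $\bar A$ has spectral radius less than $\mu$. The positive row vector $w=(1,\dots,1)\sum_{n\ge0}(\bar A/\mu)^n$ satisfies $w\bar A<\mu w$.

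We can therefore choose $p_j$ interior to $e_j$ with $\sum_iw_ia_{ij}(p_j)<\mu w_j$, avoiding the orbits of the images of natural vertices. Each component of $T\setminus\bigcup_jGp_j$ contains exactly one natural vertex. Send each natural vertex $v$ to the natural vertex in the component of $f(v)$, and extend linearly. The new matrix is $A=(a_{ij}(p_j))$, and $wA<\mu w$.

*Step 2: a minimizer.* Take a maximal proper $G$-invariant set of edges whose images cross only edges in the set, and collapse it. We obtain a straight representative whose matrix is a diagonal block of $A$. By maximality this block is irreducible or is the $1\times1$ zero matrix. In the latter case the map is constant and (a) holds.

So the block is irreducible. Give the edges their Perron–Frobenius lengths. The map then stretches every edge by the Perron–Frobenius eigenvalue, which lies in $[1,\mu]$.

There are finitely many irreducible nonnegative integer matrices of bounded size and bounded spectral radius. So the infimum of the Lipschitz constants of all representatives is attained by a map $f$ of this form. Let $\lambda$ be its stretch factor. If $\lambda=1$, the matrix is a permutation matrix and (b) holds.

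*Step 3: folding.* Suppose that $\lambda>1$ and (b) fails. We construct a representative with a smaller Lipschitz constant.

For directions $\eta,\eta'$ at a common vertex, let $n(\eta,\eta')\le\infty$ be the first iterate of $f$ that identifies them. If this number were infinite for every turn in every path $f(e)$, then (b) would hold. So some point $x$ interior to an edge has its two directions sent to a pair with $1\le n(\eta,\eta')=k<\infty$.

Choose a small $\epsilon>0$. For every pair of directions with $1\le n(\eta,\eta')\le k$, identify their initial segments of length $\epsilon\lambda^{-n(\eta,\eta')}$. This replaces a small star around each vertex by a rooted tree, and gives a quotient simplicial $G$-tree $q:T\to T'$.

Applying $f$ lowers $n(\eta,\eta')$ by one and multiplies lengths by $\lambda$. So $f$ descends to a $\lambda$-Lipschitz map $f':T'\to T'$. Also, $f^k$ factors through $q$. Since $f^k$ is nonconstant on every interval, $\phi^k$ embeds each edge stabilizer of $T'$ in an edge stabilizer of $T$. Since (a) fails, $G$ fixes no point of $T'$. Thus the minimal subtree of $T'$ belongs to $\mathcal T_0$.

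The map $f'$ folds in half a small open interval $U$ centred at $q(x)$ and lying inside an edge. Make $f'$ constant on each translate of $U$, and call the resulting equivariant $\lambda$-Lipschitz map $h$.

Every interval in $T$ has an iterate under $f$ that covers an edge, because $\lambda>1$. By irreducibility, a further iterate contains a translate of $x$. Thus every edge $I$ of $T'$ has an iterate under $f'$ that meets $GU$. Considering the first such iterate gives $\operatorname{len}(h^N|_I)<\lambda^N|I|$ for all large $N$, where path length is measured without tightening. Since there are finitely many orbits of edges, there are $N$ and $\mu<\lambda$ with $\operatorname{len}(h^N|_I)\le\mu^N|I|$ for all $I$.

Define a new invariant path metric on $T'$ by
$$|\sigma|'=\sum_{n=0}^{N-1}\mu^{-n}\operatorname{len}(h^n\circ\sigma).$$
For each edge $I$,
$$|h\circ I|'=\mu\big(|I|'-|I|+\mu^{-N}\operatorname{len}(h^N|_I)\big)\le\mu|I|'.$$
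Replace $h$ on each edge by a constant-speed geodesic, restrict to the minimal subtree, and compose with the projection to that subtree. This gives a $\mu$-Lipschitz representative, a contradiction. ∎

## 5. A reduction theorem

**Theorem 5.1.** *Assume (∗). Let $\mathcal P$ be a $\Gamma$-conjugation-invariant family of infinite finitely generated subgroups of $K$, whose members contained in $G$ are elliptic in $T_0$. Let $\mathcal X$ be a conjugation-invariant set of subgroups of $\Gamma$ with the following properties.*

- **(X0)** *$\mathcal X$ contains the virtually cyclic subgroups, and the sub-tori whose base is two-ended or is a vertex stabilizer of $T_0$.*
- **(X1)** *A finitely generated subgroup $L$ lies in $\mathcal X$ if it is hyperbolic relative to members of $\mathcal X$, with every member of $\mathcal P$ contained in $L$ parabolic.*
- **(X2)** *A finitely generated subgroup $L$ lies in $\mathcal X$ if it acts on a simplicial tree with vertex stabilizers in $\mathcal X$, with edge stabilizers meeting $K$ in finite groups, and with every member of $\mathcal P$ contained in $L$ elliptic.*

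*Then $\Gamma\in\mathcal X$.*

*Proof.* We use induction on $\nu(G)$. By (X0), we may assume that $G$ is neither virtually cyclic nor elliptic in $T_0$. Take $f:T\to T$ from Proposition 4.2.

Let $T_\infty$ be the set of classes $[p,n]$, with $p\in T$ and $n\in\mathbb Z$, under the identifications $[p,n]=[f(p),n+1]$. The group $\Gamma$ acts on it by
$$\gamma[p,n]=[(t^{-n-\chi(\gamma)}\gamma t^n)\,p,\ n+\chi(\gamma)],\tag{2}$$
where $n$ is large enough that the element in parentheses lies in $G$. Every member of $\mathcal P$ is conjugate into $G$, so it fixes a point of $T_\infty$.

**Claim 1.** *The stabilizer $\Gamma_\xi$ of every $\xi\in T_\infty$ lies in $\mathcal X$.*

Suppose first that $\xi$ is not represented by a vertex. Each finite subset of $\Gamma_\xi\cap K$ is conjugate into an edge stabilizer of $T$. So $|\Gamma_\xi\cap K|\le M$, and $\Gamma_\xi$ is virtually cyclic.

Otherwise, after translating, $\xi=[v,0]$ for a vertex $v$ whose $G$-orbit is periodic under $f$. Let $m$ be the least period, and write $f^m(v)=gv$. Then $s=t^mg$ fixes $\xi$, and $s^{-1}G_vs\le G_v$. By (2), $\chi(\Gamma_\xi)=m\mathbb Z$.

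We have $s^j=t^{jm}g_j$ with $g_j\in G$ and $f^{jm}(v)=g_jv$. If $k\in K$ fixes $\xi$, then for large $j$ the element $t^{-jm}kt^{jm}\in G$ fixes $f^{jm}(v)$. That is, $s^{-j}ks^j\in G_v$. Hence $\Gamma_\xi=\langle G_v,s\rangle$.

This sub-torus satisfies (∗) for the action of $G_v$ on $T_0$. Let $G_w$ be a vertex stabilizer of $T_0$. If $G_v\cap G_w$ is infinite, then $G_w\le G_v$, because $G_w$ is elliptic in $T$ and edge stabilizers are finite. So (X0)–(X2) pass to the members of $\mathcal X$ and $\mathcal P$ contained in $\Gamma_\xi$. Lemma 4.1 and induction prove the claim.

In case (a), the infinite group $\phi^k(G)$ fixes a unique point $v$, which is a vertex. The infinite group $\phi^{k+1}(G)$ fixes both $v$ and $f(v)$, so $f(v)=v$. Then $\Gamma$ fixes $[v,0]$, and Claim 1 applies.

Note that a direct limit of simplicial trees, under maps sending edges to edges, is a tree: a circuit would lift to a finite stage. So in case (b) with $\lambda=1$, the set $T_\infty$ is a simplicial tree. Its edge stabilizers meet $K$ in finite groups, and Claim 1 and (X2) apply.

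From now on assume (b) with $\lambda>1$, and scale $T$ so that its edges have length at most $1$. We form the usual limit tree, as in [GJLL]. For $\xi=[p_n,n]$ and $\xi'=[p'_n,n]$, put
$$d(\xi,\xi')=\lim_{n\to\infty}\lambda^{-n}d_T(p_n,p'_n).$$
The sequence is nonincreasing. The associated metric space $R$ is path-connected and $0$-hyperbolic, so it is an $\mathbb R$-tree. Each $\gamma\in\Gamma$ multiplies distances by $\lambda^{-\chi(\gamma)}$.

Let $\iota_n:T\to R$ send $p$ to the image of $[p,n]$. By (b), $\iota_0$ embeds each edge isometrically. Take the images of edge orbit representatives as the arcs $e_i$ of §3. Then (T1) holds because $T$ is connected, and (T2) holds because $\iota_n=\iota_{n+1}\circ f$.

**Claim 2.** *The pointwise stabilizer in $K$ of an arc of $R$ has order at most $M$. The same holds for the stabilizer in $K$ of a direction.*

Let a finite set $\Omega\subset K$ fix an arc pointwise. The arc contains a tile, and hence an arc $\iota_n(e)$, with $e$ an edge, for each large $n$. After conjugating by $t^n$, we may assume that $\Omega\subset G$ and that $\Omega$ fixes $\iota_0(e)$ pointwise.

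Let $g\in\Omega$. The geodesics $f^n(e)$ and $f^n(ge)$ have length $\lambda^n|e|$, and their corresponding endpoints are $o(\lambda^n)$ apart. So for large $n$, the middle third of the first lies in the second. For $p$ in the middle third of $e$, we get $f^n(p)=f^n(gp')$ with $p'\in e$. Then $\iota_0(p)=g\iota_0(p')=\iota_0(p')$, so $p=p'$.

Thus $\phi^n(\Omega)$ fixes an arc of $T$ for large $n$, and $|\Omega|\le M$. A finite set of isometries fixing a direction fixes an arc, which gives the second assertion.

**Claim 3.** *If $x\in R$ and $\Gamma_x$ is finitely generated, then $\Gamma_x\in\mathcal X$.*

The set $Z_n=\iota_n^{-1}(x)$ meets each edge of $T$ in at most one point. Let $\Sigma_n$ be the bipartite tree whose vertices are the points of $Z_n$ and the components of $T\setminus Z_n$. A point is joined to each component whose closure contains it.

Since $f^{-1}(Z_{n+1})=Z_n$, the map $f$ induces maps $\Sigma_n\to\Sigma_{n+1}$ sending edges to edges. Their direct limit $\Sigma$ is a tree, and $\Gamma_x$ acts on it by (2).

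The vertices of the first kind are the points of $T_\infty$ over $x$. Their stabilizers lie in $\mathcal X$ by Claim 1. A vertex of the second kind determines a direction at $x$. By Claim 2 its stabilizer meets $K$ in a finite group, and so is virtually cyclic. The same follows for edge stabilizers.

A member of $\mathcal P$ contained in $\Gamma_x$ fixes a point of $T_\infty$. This point lies over $x$ by Claim 2, so the subgroup is elliptic in $\Sigma$. Now (X2) proves the claim.

**Suppose that (T3) holds.** Apply Theorem 3.1. The peripheral subgroups lie in $\mathcal X$ by (R1) and Claim 3. Each member of $\mathcal P$ fixes a point of $R$. By Claim 2 this point has infinite valence, so it lies in $V$. Hence (X1) gives $\Gamma\in\mathcal X$.

**Suppose that (T3) fails.** We first recall a standard commutator argument. Let $a,b\in K$ have translation lengths $\tau_a,\tau_b>0$ in $R$, and suppose their axes share an arc longer than $2(M\tau_a+\tau_b)$. The commutators $[a^i,b]$, for $0\le i\le M$, fix a common arc. By Claim 2 two of them coincide, so $b$ commutes with a nontrivial power of $a$. Hence the axes are equal.

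Call a line *axial* if it is the axis of elements of $K$ with arbitrarily small positive translation lengths. By this argument, distinct axial lines share at most one point.

We show that an axial line exists. Take distinct elements $\gamma_i$ with $\gamma_iA$ and $B$ $\varepsilon$-close. Their heights are bounded. After passing to a subsequence, the heights are equal, all $\gamma_iA$ contain a common arc $W$, and the maps $\gamma_i^{-1}:W\to A$ converge uniformly.

For large $i,j$, the element $\gamma_j\gamma_i^{-1}\in K$ translates the middle third of $W$ along $W$, by an amount tending to zero. For fixed $i$, this amount is zero for at most $M$ values of $j$. So there are elements with arbitrarily small positive translation lengths whose axes contain a fixed arc. Eventually these axes coincide, and the common axis is axial.

An axial line contains a tile. By irreducibility it contains a translate of every tile, so every tile lies in an axial line. Form the incidence graph of points of $R$ and axial lines, a variant of Guirardel's skeleton [Gu]. It is connected by (T1). It has no circuit, since a circuit would give a closed path in $R$ without backtracking. So it is a tree.

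By Claim 2, its edge stabilizers meet $K$ in groups of order at most $2M$. They are therefore virtually cyclic, and all vertex stabilizers are finitely generated. The members of $\mathcal P$ are elliptic, and the stabilizers of points lie in $\mathcal X$ by Claim 3. By (X2) and (X0), it remains to show that the stabilizer $\Gamma_\ell$ of an axial line is a sub-torus with two-ended base.

Put $H_n=\Gamma_\ell\cap G_n$. It acts on $\ell$ by isometries with finite kernel, so it contains no nonabelian free group. For large $n$, the group $t^{-n}H_nt^n$ contains an element with no fixed point in $T$. It therefore preserves an end or a pair of ends of $T$. Since edge stabilizers have bounded order, $H_n$ is two-ended.

If $\Gamma_\ell\le K$, then finite generation gives $\Gamma_\ell=H_n$ for large $n$. This is impossible, because $\ell$ is axial. So we may choose $s\in\Gamma_\ell$ of least positive height $m$. For large $n$ we have $s\in t^mG_n$, and then $s^jG_ns^{-j}=G_{n+jm}$ for all $j\ge0$. Hence $s^{-1}H_ns\le H_n$ and $\Gamma_\ell=\langle H_n,s\rangle$. ∎

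## 6. Constructing the peripheral structure

Assume (A) or (B) from now on.

Polynomial sequences are closed under termwise products, inverses, and conjugation by a fixed element of $\Gamma$. So $\operatorname{Pol}(s)$ is a subgroup normalized by $s$, and $\operatorname{Pol}(s^a)=\operatorname{Pol}(s)$ for $a\ge1$.

For positive $s,u$, write $s\approx u$ if there are $a,b\ge1$ such that $\chi(s^a)=\chi(u^b)$ and $(s^{-an}u^{bn})_n$ is polynomial. This is an equivalence relation. Sequences of this form are the "palangres" of [CHHL].

**Lemma 6.1.** *For a subgroup $Q\le\Gamma$ and a positive $s\in Q$, the following are equivalent.*

1. *$Q\cap K\le\operatorname{Pol}(s)$.*
2. *All positive elements of $Q$ are equivalent.*
3. *$ksk^{-1}\approx s$ for all $k\in Q\cap K$.*

*Proof.* Assume (1), and let $u\in Q$ be positive. Write $u^b=s^ak$ with $k\in Q\cap K$. Then
$$s^{-an}u^{bn}=(s^{-a(n-1)}ks^{a(n-1)})\cdots(s^{-a}ks^a)\,k$$
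is polynomial, which gives (2). Clearly (2) implies (3). Under (3), the sequence $s^{-an}ks^{an}k^{-1}$ is polynomial for some $a$. So $k\in\operatorname{Pol}(s^a)=\operatorname{Pol}(s)$. ∎

Call such a subgroup $Q$ *polynomial*. A *BS pair* consists of an element $c\in K$ of infinite order and a positive $s$ with $s^{-1}cs=c^d$ for some $d\ge1$.

A subgroup is *admissible* if it is polynomial and, in setting (A), is two-ended or contains a BS pair. A finitely generated $L\le\Gamma$ is *good* if it is hyperbolic relative to admissible subgroups, with every member of $\mathcal P$ contained in $L$ parabolic.

Virtually cyclic subgroups are good. Finitely generated admissible subgroups $L$ are good, with structure $\{L\}$. By (R3), good subgroups satisfy (X1). The next lemma shows that they satisfy (X2). The gluing of graphs in its proof follows Bigdely–Wise [BW].

**Lemma 6.2.** *Let a finitely generated $L\le\Gamma$ act on a simplicial tree, with every member of $\mathcal P$ contained in $L$ elliptic. Suppose the vertex stabilizers are good, with structures chosen equivariantly. Suppose each infinite edge stabilizer contains a positive element, and is either two-ended or parabolic at both endpoints. Then $L$ is good.*

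*Proof.* Pass to a cocompact invariant subtree. Assume first that all edge stabilizers are infinite. Using (R2), add two-ended subgroups to the vertex structures so that each edge stabilizer is parabolic at both endpoints. The added subgroups contain positive elements, so they meet $K$ in finite groups and are admissible.

Choose fine hyperbolic graphs $Y_v$ for these structures, equivariantly. For each edge $e=vw$, identify the unique vertices of $Y_v$ and $Y_w$ fixed by $L_e$. The graphs are glued at single points in the pattern of a tree, so every circuit lies in one $Y_v$. The resulting graph $Y$ is connected, fine and hyperbolic. The action of $L$ is cocompact with finite edge stabilizers, and the members of $\mathcal P$ contained in $L$ fix vertices.

Let $Q$ be an infinite stabilizer of a vertex $y$ of $Y$. The vertices identified to form $y$, together with the identifications, form a tree on which $Q$ acts. Its vertex stabilizers $Q_i$ are admissible, and adjacent ones share a positive element. So all positive elements of all the $Q_i$ are equivalent. Fix one such element $s$. Since $Q$ permutes the $Q_i$, Lemma 6.1(3) shows that $Q$ is polynomial.

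In setting (A), suppose that no $Q_i$ contains a BS pair. Then all the $Q_i$ are two-ended and commensurable, so $Q$ commensurates $\langle s\rangle$. Comparing heights, each element of $Q$ commutes with a positive power of $s$. If $Q\cap K$ is finite, then $Q$ is two-ended. Otherwise $Q\cap K$ has an element of infinite order, because torsion subgroups of $G$, and hence of $K$, have bounded order. This gives a BS pair. So $Q$ is admissible.

In general, collapse all edges with infinite stabilizer. The collapsed tree shows that $L$ is hyperbolic relative to its infinite vertex stabilizers. These are good by the first case, and (X1) applies. ∎

**Lemma 6.3.** *A sub-torus $L=\langle H,s\rangle$ with two-ended base is admissible.*

*Proof.* For suitable $m$, the $m$-th powers in $H$ generate an infinite cyclic group $\langle c\rangle$ of finite index. Every endomorphism of $H$ preserves this subgroup. So $s^{-2}cs^2=c^d$ with $d\ge1$, which gives a BS pair.

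If $d=1$, comparing indices shows that $s$ normalizes $H$. Since $\operatorname{Out}(H)$ is finite, a positive element of $L$ centralizes $H=L\cap K$. So $L$ is polynomial.

If $d\ge2$, then $\langle c\rangle$ lies in a member of $\mathcal C$. In (A) this is the definition. In (B), $c$ cannot be loxodromic in $G$, since the groups $\langle s^{2n}cs^{-2n}\rangle$ would form a strictly increasing chain in $E(c)$. So all elements of $H$ have length at most $2$ in a single alphabet. Hence $H\le\operatorname{Pol}(s)$, and therefore $L\cap K\le\operatorname{Pol}(s)$. ∎

**Lemma 6.4.** *Let $H\le K$ be finitely generated, and either virtually free or virtually a closed hyperbolic surface group. Suppose that $H$ contains no member of $\mathcal P$ and is normalized by a positive element $s$. Then $L=\langle H,s\rangle$ is good.*

*Proof.* If $H$ is virtually free, apply Theorem 5.1 to $L$ and its good subgroups, taking for $T_0$ a cocompact $H$-tree with finite stabilizers. Lemma 6.3 gives (X0).

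Otherwise, let $H_0\le H$ be a characteristic closed orientable surface subgroup of finite index. We use the Nielsen–Thurston classification [FM] of the mapping class induced by $s^2$ on $H_0$.

If it is pseudo-Anosov, then $\langle H_0,s^2\rangle$ is hyperbolic [Th]. It has finite index in $L$, so $L$ is hyperbolic.

If it has finite order, some positive $u\in L$ centralizes $H_0$ and acts trivially on $H/H_0$. Since $H_0$ has trivial centre, $u$ centralizes $H$. So $L$ is admissible.

In the remaining case its canonical reduction system is nonempty. This system is unchanged by taking nonzero powers. So it is invariant under the virtually cyclic image of $L$ in $\operatorname{Out}(H_0)$, and $L$ acts on the dual tree. There are finitely many $H$-orbits of edges, so all stabilizers contain positive elements. The vertex stabilizers are good by the virtually free case. The edge stabilizers are virtually $\mathbb Z^2$, so they are parabolic by (R2). Apply Lemma 6.2. ∎

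We now use three known results.

**Accessibility** (Dunwoody; see [GL, §§2–3] for the relative version). The group $G$ acts cocompactly on a tree $T_0$ with finite edge stabilizers and with the members of $\mathcal P$ elliptic, such that each infinite vertex stabilizer $H$ has the following property. It is hyperbolic relative to the members of $\mathcal P$ that it contains, and it does not split over a finite group relative to them.

**The co-Hopf property.** Every injective endomorphism of a one-ended hyperbolic group is surjective. This is due to Sela [Se] in the torsion-free case and to Moioli [Mo] in general. We use it only in setting (A).

**The canonical JSJ tree** [GL, §§3–4]. Let $H\notin\mathcal P$ be an infinite vertex stabilizer as above. Then $H$ acts cocompactly on a tree, possibly a point, that is invariant under all automorphisms preserving its peripheral structure. Peripheral subgroups are elliptic. Edge stabilizers are infinite and finitely generated. Each vertex stabilizer $H_v$ is of one of the following types.

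- It is peripheral.
- It is two-ended or rigid. In both cases, each automorphism as above that fixes $v$ induces an element of finite order in $\operatorname{Out}(H_v)$.
- It is quadratically hanging with finite fibre. Then it is virtually free or virtually a closed hyperbolic surface group. Its incident edge groups are two-ended, and it meets peripheral subgroups in virtually cyclic groups.

**Proposition 6.5.** *$\Gamma$ is good.*

*Proof.* Take $T_0$ from accessibility. Then (∗) holds. In (A), the image of a vertex stabilizer is finite or one-ended. In (B), twisting the action on $T_0$ by $\phi$ gives another splitting over finite groups relative to $\mathcal P$, in which the vertex stabilizers are elliptic.

By Theorem 5.1 and Lemmas 6.2 and 6.3, it suffices to show that a sub-torus $L=\langle H,s\rangle$ is good when $H$ is an infinite vertex stabilizer of $T_0$.

First, $s$ normalizes $H$. In (A) this is the co-Hopf property. In (B), the group $sHs^{-1}$ is elliptic and contains the maximal elliptic subgroup $H$.

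If $H\in\mathcal P$, then $L$ is admissible. Otherwise $L=H\rtimes\langle s\rangle$ acts on the JSJ tree of $H$. Each vertex or edge stabilizer in $L$ is the corresponding stabilizer in $H$, extended by a positive element.

At a peripheral vertex, $L_v$ is admissible. At a two-ended or rigid vertex, a positive element of $L_v$ centralizes $H_v$, so again $L_v$ is admissible. Give these groups the structure $\{L_v\}$. At a quadratically hanging vertex, $L_v$ is good by Lemma 6.4. The incident edge stabilizers are virtually $\mathbb Z^2$, and hence parabolic. Lemma 6.2 now shows that $L$ is good. ∎

## 7. Proof of the Main Theorem

The next lemma is a form of the exponential divergence argument mentioned in [DK, §1].

**Lemma 7.1.** *Let $\Gamma$ be hyperbolic relative to a family $\mathcal Q'$ for which the members of $\mathcal P$ are parabolic.*

1. *For each alphabet $F$ there is $C$ such that, for $x\in\Gamma$ and $k\in K$, every vertex $v$ of a relative geodesic from $x$ to $xk$ satisfies $|\chi(v)-\chi(x)|\le C\log(2+|k|_F)$.*
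2. *If $\operatorname{Pol}(s)$ is infinite, then $s$ and $\operatorname{Pol}(s)$ lie in a common member of $\mathcal Q'$.*
3. *If $g\in G$ is loxodromic, then $\|\phi^n(g)\|_F$ grows at least exponentially for every alphabet $F$.*

*Proof.* (1) Members of $\mathcal C$ are parabolic, by hypothesis in (B) and by (R2) in (A). Apart from finitely many letters, each letter of $F$ therefore has the form $gqg^{-1}$. Here $g$ lies in a fixed finite set, $q$ lies in a representative peripheral subgroup, and $\chi(q)=0$.

So $x$ and $xk$ are joined by a relative path of length $O(|k|_F)$ whose vertices all have height $\chi(x)+O(1)$. Bisect this path repeatedly and apply (R4). This shows that $v$ is within $d_S$-distance $O(\log(2+|k|_F))$ of a vertex of the path. Since $\chi$ is Lipschitz for $d_S$, the estimate follows.

(2) If $s$ is loxodromic, add the conjugates of $E(s)$ to $\mathcal Q'$. In either case $s$ now lies in a peripheral subgroup $Q$, which we take as a representative. Suppose $k\in\operatorname{Pol}(s)\setminus Q$, and include $k$ in $S$.

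Let $v_n$ be the last vertex in $Q$ on a relative geodesic from $s^n$ to $ks^n$. Follow the rest of this geodesic, and then the edges $ks^n\to k\to1$. This path has no edge with both ends in $Q$, so (R5) gives $d_S(v_n,1)\le\Delta$. But (1) gives $\chi(v_n)=n\chi(s)+O(\log n)$, a contradiction.

Thus $\operatorname{Pol}(s)\le Q$. For loxodromic $s$ the group $E(s)\cap K$ is finite, so $s$ was parabolic from the start.

(3) Add the conjugates of $E=E(g)$ to $\mathcal Q'$, with $E$ as a representative. Note that $\chi(E)=0$. Choose $N$ such that $\langle g^N\rangle$ is normal in $E$ and $d_S(1,g^N)>\Delta$.

A $G$-conjugate of $\phi^n(g)$ has the form $w=x^{-1}gx$ with $\chi(x)=n$. Let $\sigma$ be a shortest relative path from $x$ to $E$, ending at $e$. The reverse of $\sigma$, a relative geodesic $[x,g^Nx]$, and $g^N\sigma$ together join $e$ to $g^Ne$. Since $d_S(e,g^Ne)>\Delta$, (R5) shows that $[x,g^Nx]$ meets $E$. As $g^Nx=xw^N$, part (1) gives
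$$n\le C\log(2+N|w|_F).\qquad∎$$

**Proof of the Main Theorem.** (1) Take the structure given by Proposition 6.5, and discard its two-ended members using (R3). Call the result $\mathcal Q_0$. The members of $\mathcal P$ remain parabolic.

Let $Q\in\mathcal Q_0$ and let $s\in Q$ be positive. The group $Q\cap K$ is infinite and lies in $\operatorname{Pol}(s)$. By Lemma 7.1(2) and (R1), $Q\cap K=\operatorname{Pol}(s)$, and $Q$ is the normalizer of this group. In particular $Q=\operatorname{Pol}(s)\rtimes\mathbb Z$.

Conversely, if $\operatorname{Pol}(s)$ is infinite, then $s$ lies in a member of $\mathcal Q_0$ by Lemma 7.1(2). Hence $\mathcal Q_0=\mathcal Q$.

(2) In any structure as in the statement, an infinite $\operatorname{Pol}(s)$ is parabolic by Lemma 7.1(2). By (R1), so is its normalizer. In (A), suppose that some $Q\in\mathcal Q$ were hyperbolic relative to proper subgroups. Then (R3) would give a structure on $\Gamma$ in which $Q$ is not parabolic, a contradiction.

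(3) The exponential bound is Lemma 7.1(3). Suppose that $g\in\operatorname{Pol}(s)$, with alphabet $F$, and put $m=\chi(s)$. Choose $j$ so that $F'=t^{-j}Ft^j\subset G$ and $u=t^{-j}st^j\in t^mG$. The element $u^{-n}\phi^j(g)u^n$ has polynomially bounded $F'$-length, and it is conjugate in $G$ to $\phi^{mn+j}(g)$. So the union of $F',\phi(F'),\dots,\phi^{m-1}(F')$ and a finite generating set of $G$ is an alphabet with the required property. ∎

## 8. Proofs of the corollaries

**Proof of Corollary 1.** Apply the Main Theorem in setting (B) with $\mathcal P=\emptyset$. Part (3) gives the growth dichotomy, since elements of finite order lie in finitely many conjugacy classes.

By part (3) and (R1), the maximal subgroups in the statement are exactly the groups $A=Q\cap G$ with $Q\in\mathcal Q$. They form an almost malnormal family by (R1). There are finitely many $G$-conjugacy classes of them, because each $Q$ contains a positive element. The suspension of $A$ is its normalizer $Q$.

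It remains to prove quasiconvexity. Fix a positive $s\in Q$, and put $\psi(g)=s^{-1}gs$. By part (2), replacing $\phi$ by $\phi^{-1}$ does not change $\mathcal Q$. So for $a\in A$, the length of $\psi^n(a)$ is polynomially bounded in $|n|$ for all $n\in\mathbb Z$.

Let $u_0$ be a vertex of a geodesic $[1,a]$ in $G$. By the Morse lemma, there are vertices $u_n\in[1,\psi^n(a)]$, for $n\in\mathbb Z$, with $d_G(u_{n+1},\psi(u_n))$ uniformly bounded. The points $x_n=s^nu_n$ have uniformly bounded steps and have height $n\chi(s)$. So they form a $d_S$-quasigeodesic, with constants independent of $a$ and $u_0$.

Take $Q$ as a representative. Let $y_n$ be the last vertex in $Q$ on a relative geodesic from $s^n$ to $x_n$. Lemma 7.1(1) gives $|\chi(y_n)|\to\infty$ as $|n|\to\infty$. By (R5), applied to the path through $y_0,x_0,x_n,y_n$, a relative geodesic $[x_0,x_n]$ meets $Q$ when $|n|$ is large.

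The vertices of a relative geodesic lie uniformly $d_S$-near any $d_S$-quasigeodesic with the same endpoints [Hr, Lemma 8.8]. So there are $i\le0\le j$ with $x_i$ and $x_j$ uniformly near $Q$. A quasigeodesic with endpoints near a peripheral subgroup stays uniformly near it [DS, Lemma 4.15]. Hence $u_0\in Qb$ for some $b$ in a fixed finite set. Each $Qb\cap G$ is empty or a right coset of $A$. So $d_G(u_0,A)$ is uniformly bounded. ∎

**Proof of Corollary 2.** Hyperbolic groups contain no Baumslag–Solitar groups, so (1) implies (2). If $h^{-1}\phi^n(g)h=g^d$ with $g$ of infinite order, then the sub-torus $\langle g,t^nh\rangle$ is $BS(1,d)$. So (2) implies (3).

If $\Gamma$ is not hyperbolic, then $\mathcal Q\ne\emptyset$. Its members are admissible and not two-ended, so there is a BS pair $(c,s)$. After conjugating by a power of $t$, we have $c\in G$ and $s\in t^nG$ with $n\ge1$. Then (3) fails. ∎

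**Proof of Corollary 3.** We follow the strategy of [BFW, AGH], and use the conjecture in the form considered in [AGH]. The following facts are collected in [AGH, §§1–2].

- The class of groups satisfying it is closed under subgroups, finite-index overgroups, finite direct products and directed colimits.
- It contains hyperbolic groups, solvable groups, and suspensions of one-ended hyperbolic groups.
- It contains every group that is hyperbolic relative to members of the class (Bartels).
- It contains every group that acts acylindrically on a tree with vertex stabilizers in the class (Knopf).

Let $\mathcal X$ be the set of subgroups of $\Gamma$ in this class. Note that $K\in\mathcal X$. We apply Theorem 5.1 with $\mathcal P=\emptyset$ and the tree $T_0$ of §6.

Sub-tori with two-ended base are virtually solvable. Sub-tori with one-ended hyperbolic base are suspensions, by the co-Hopf property. This gives (X0), and Bartels' theorem gives (X1).

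For (X2), declare two edges equivalent if they are equal or have commensurable infinite stabilizers. Since edge stabilizers are virtually cyclic, the classes span subtrees, called cylinders. The incidence graph of vertices and cylinders is a tree.

The pointwise stabilizer of a segment of length six in this tree fixes two inequivalent edges of the original tree, so it is finite. Finite subgroups of $\Gamma$ lie in $K$ and have bounded order. So the action is acylindrical.

An infinite cylinder stabilizer commensurates $\langle s\rangle$ for some positive $s$. Each of its finitely generated subgroups therefore lies in the centralizer $Z$ of some $s^a$ with $a\ge1$. The group $Z$ contains $(Z\cap K)\times\langle s^a\rangle$ with finite index, so $Z\in\mathcal X$. Hence cylinder stabilizers lie in $\mathcal X$, and Knopf's theorem gives (X2). ∎

## References

- [AGH] N. Andrew, Y. Guerch, S. Hughes, *Automorphisms of relatively hyperbolic groups and the Farrell–Jones conjecture*, arXiv:2311.14036.
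- [Bes] M. Bestvina, *A Bers-like proof of the existence of train tracks for free group automorphisms*, Fund. Math. 214 (2011).
- [BFW] M. Bestvina, K. Fujiwara, D. Wigglesworth, *The Farrell–Jones conjecture for hyperbolic-by-cyclic groups*, IMRN (2023).
- [BH] M. Bestvina, M. Handel, *Train tracks and automorphisms of free groups*, Ann. of Math. 135 (1992).
- [BW] H. Bigdely, D. Wise, *Quasiconvexity and relatively hyperbolic groups that split*, Michigan Math. J. 62 (2013).
- [Bo1] B. Bowditch, *Relatively hyperbolic groups*, Internat. J. Algebra Comput. 22 (2012).
- [Bo2] B. Bowditch, *Uniform hyperbolicity of the curve graphs*, Pacific J. Math. 269 (2014).
- [Br] P. Brinkmann, *Hyperbolic automorphisms of free groups*, GAFA 10 (2000).
- [CHHL] R. Coulon, A. Hilion, C. Horbez, G. Levitt, *PolExp growth for automorphisms of toral relatively hyperbolic groups*, arXiv:2512.05569.
- [DK] F. Dahmani, S. Krishna M S, *Relative hyperbolicity of hyperbolic-by-cyclic groups*, Groups Geom. Dyn. 17 (2023); arXiv:2006.07288.
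- [DKM] F. Dahmani, S. Krishna M S, J. P. Mutanguha, *Hyperbolic hyperbolic-by-cyclic groups are cubulable*, arXiv:2306.15054.
- [DL] F. Dahmani, R. Li, *Relative hyperbolicity for automorphisms of free products and free groups*, J. Topol. Anal. 14 (2022).
- [DS] C. Druţu, M. Sapir, *Tree-graded spaces and asymptotic cones of groups*, Topology 44 (2005).
- [FM] B. Farb, D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.
- [GJLL] D. Gaboriau, A. Jaeger, G. Levitt, M. Lustig, *An index for counting fixed points of automorphisms of free groups*, Duke Math. J. 93 (1998).
- [GaL] F. Gautero, M. Lustig, *The mapping-torus of a free group automorphism is hyperbolic relative to the canonical subgroups of polynomial growth*, arXiv:0707.0822.
- [Gh] P. Ghosh, *Relative hyperbolicity of free-by-cyclic extensions*, Compos. Math. 159 (2023).
- [Gu] V. Guirardel, *Limit groups and groups acting freely on $\mathbb R^n$-trees*, Geom. Topol. 8 (2004).
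- [GL] V. Guirardel, G. Levitt, *Splittings and automorphisms of relatively hyperbolic groups*, Groups Geom. Dyn. 9 (2015).
- [Hr] G. C. Hruska, *Relative hyperbolicity and relative quasiconvexity for countable groups*, Algebr. Geom. Topol. 10 (2010).
- [KW] I. Kapovich, D. Wise, *The equivalence of some residual properties of word-hyperbolic groups*, J. Algebra 223 (2000).
- [Kr] Swathi Krishna, *Relative hyperbolicity of ascending HNN extension of groups*, arXiv:2412.08140.
- [Li] P. Linnell, *On accessibility of groups*, J. Pure Appl. Algebra 30 (1983).
- [Lt] M. Linton, *The geometry of subgroups of mapping tori of free groups*, arXiv:2510.03145.
- [Ly] R. Lyman, *Train track maps on graphs of groups*, Groups Geom. Dyn. 16 (2022).
- [Mo] C. Moioli, *Graphes de groupes et groupes co-hopfiens*, doctoral thesis, Université de Toulouse, 2013.
- [Mu] J. P. Mutanguha, *The dynamics and geometry of free group endomorphisms*, Adv. Math. 384 (2021).
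- [OA] OpenAI, *A torsion-free hyperbolic group that is not residually finite*, preprint, 2026.
- [O1] D. Osin, *Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems*, Mem. Amer. Math. Soc. 179 (2006).
- [O2] D. Osin, *Elementary subgroups of relatively hyperbolic groups and bounded generation*, Internat. J. Algebra Comput. 16 (2006).
- [O3] D. Osin, *Peripheral fillings of relatively hyperbolic groups*, Invent. Math. 167 (2007).
- [Se] Z. Sela, *Structure and rigidity in (Gromov) hyperbolic groups and discrete groups in rank 1 Lie groups II*, GAFA 7 (1997).
- [Th] W. Thurston, *Hyperbolic structures on 3-manifolds, II*, arXiv:math/9801045.
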